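# Taylor–Wiles primes in place of Euler systems: Selmer groups of triple products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Kolyvagin's theorem for triple products of modular forms: a non-zero diagonal cycle class generates the Bloch–Kato Selmer group. This holds for every prime $p$. In unbalanced weights and at ordinary primes, we prove that non-vanishing of the central $L$-value forces the Selmer group to vanish. No Euler system is used. We show that the diagonal class survives first-order deformation of one form at Taylor–Wiles primes, and that this property alone bounds the Selmer group.

## 1. Introduction

Kolyvagin's method bounds a Selmer group once a non-zero class is known to be the first term of an Euler or Kolyvagin system. Mazur and Rubin [MR] proved that Kolyvagin systems exist abstractly, and Büyükboduk [B] proved that they deform along the cyclotomic tower. As [B] stresses, these systems have no a priori link with $L$-values, and the Euler systems which supply that link are rare. The triple product of modular forms is a basic case beyond the reach of the method. It has a distinguished class, the diagonal cycle, but no known Euler system.

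### Previous results

- When one of the three forms has complex multiplication (CM), diagonal cycles give an anticyclotomic Euler system. Alonso–Castella–Rivero [ACR] and Castella–Do [CD] deduced results in ranks zero and one, under ordinarity and large image hypotheses. When one form is an Eisenstein series, one has the Euler system of [KLZ].
- Y. Liu [YL] treated twisted triple products over real quadratic and cubic fields by level raising.
- For three general forms of weight two, the rank one statement is Conjecture 7.2 of Wang [W].
- In weights $(2,1,1)$ and analytic rank zero, Darmon and Rotger [DR2] proved the vanishing of the relevant Mordell–Weil group. Their method does not bound the Selmer group, whose vanishing is described as "widely open" in [GGMR].

### Results

Let $F$ be a totally real field and $B/F$ a quaternion algebra split at exactly one real place. Let $X/F$ be a Shimura curve for $B$ of neat level $K$. If $B=M_2(\mathbb Q)$, this is an open modular curve. Let $E/\mathbb Q_p$ be a sufficiently large finite extension, with ring of integers $O$.

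Let $L_1,L_2,L_3$ be $O$-local systems on $X$ of one of two kinds. Either all are trivial, or $F=\mathbb Q$ and $L_i$ comes from a lattice in $\mathrm{Sym}^{k_i-2}\otimes\det^{j_i}$. Let $\delta\in L_1\otimes L_2\otimes L_3$ be a non-zero $B^\times$-invariant vector. It exists, for suitable $j_i$, exactly when $k_1+k_2+k_3$ is even and the weights are balanced, meaning that each is less than the sum of the other two.

Let $\pi_i$ be cuspidal representations occurring in $H^1(\bar X,L_i)$ whose central characters have trivial product. Let $V_i$ be their two-dimensional Galois representations, and choose non-zero Galois-equivariant maps $\lambda_i:H^1(\bar X,L_i)\to V_i$. The representation
$$V=V_1\otimes V_2\otimes V_3(2)$$
is isomorphic to $V^D:=V^*(1)$. Pushing $\delta$ forward along the diagonal $X\to X^3$, and applying the Abel–Jacobi map and the $\lambda_i$, gives the *diagonal class* $\kappa\in H^1_f(F,V)$ of [GS, DR1, BSV]. We recall the construction in §3.1.

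**Theorem A.** *Let $p$ be any prime. Assume that $\pi_1$ is not CM and that $V$ is absolutely irreducible. If $\kappa\ne0$, then $H^1_f(F,V)=E\cdot\kappa$.*

There is no hypothesis on the residual representations or on the reduction at $p$. For example, the hypotheses on $\pi_1$ and $V$ hold for any three non-CM elliptic curves over $\mathbb Q$ that are pairwise non-isogenous over $\bar{\mathbb Q}$. The $p$-adic Gross–Zagier formula of [DR1] gives a criterion for $\kappa\neq0$ in terms of a $p$-adic $L$-value.

Next let $f,g,h$ be cuspidal newforms of weights $k,l,m\ge 1$, with $k\ge l+m$ and with characters of trivial product. Let $V$ be the self-dual twist of the tensor product of their Galois representations.

**Theorem B.** *Assume the following.*

1. *The form $f$ is not CM, and either $V$ is absolutely irreducible or $l=m=1$.*
2. *The local root numbers of $V$ at all finite primes are $+1$. This is automatic if the three levels have no common factor.*
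3. *The prime $p\geq5$ does not divide the levels, and $f,g,h$ are ordinary at $p$.*
4. *Any form of weight one among $g,h$ has distinct Frobenius eigenvalues at $p$, and is not induced from a real quadratic field in which $p$ splits.*

*If $L(f\otimes g\otimes h,\frac{k+l+m-2}{2})\neq0$, then $H^1_f(\mathbb Q,V)=0$.*

**Corollary C.** *Let $A/\mathbb Q$ be a non-CM elliptic curve. Let $\rho_1,\rho_2$ be odd irreducible two-dimensional representations of a finite group $\mathrm{Gal}(H/\mathbb Q)$, with $\det\rho_1\det\rho_2=1$ and with conductors prime to that of $A$. Let $p\ge5$ be a good ordinary prime for $A$, unramified in $H$, at which $\rho_1,\rho_2$ satisfy condition 4. If $L(A,\rho_1\otimes\rho_2,1)\ne0$, then the $\rho_1\otimes\rho_2$-part of the Tate–Shafarevich group $\mathrm{Sha}(A/H)[p^\infty]$ is finite.*

Indeed, the $\rho_i$ are modular by Khare–Wintenberger. Theorem B then gives $(H^1_f(H,V_pA)\otimes\rho_1\otimes\rho_2)^{\mathrm{Gal}(H/\mathbb Q)}=0$.

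We do not treat balanced weights with root number $+1$. Nor do we prove that non-vanishing of the complex central derivative implies $\kappa\ne0$.

### Method

A first-order deformation of $V_1$ defines a height pairing on the Selmer group, as in Mazur–Tate [MT] and Nekovář [N]. A class that lifts to the deformation lies in the kernel of this pairing. When the deformation is ramified at an auxiliary prime $q$, the pairing is governed by the Frobenius at $q$ in a Heisenberg extension. Varying that Frobenius by commutators shows that a non-zero class which always lifts must span the Selmer group (§2).

In §3 we show that diagonal classes always lift. The cycle we use is a tame version of the twisted diagonal of [DR2]. The use of Taylor–Wiles primes up to bounded denominators is inspired by Pan and by Newton–Thorne [NT]. Deformations along tame abelian characters are used to bound Selmer groups in [Notes].

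**Conventions.** We write $O_n=O/p^n$. A *constant* is a non-zero scalar independent of $n$ and of the auxiliary prime. A sequence of objects modulo $p^n$ *converges* if, for each $m$, it is eventually constant modulo $p^m$. The cyclotomic character $\chi$ has Hodge–Tate weight $1$. Cochains are continuous, with differential $\partial$. A local class is *de Rham* if it lies in $H^1_g$.

## 2. A rigidity criterion

Let $S$ be a finite set of places containing those above $p\infty$. Put $G=\mathrm{Gal}(F_S/F)$, and write $G_v$ for the absolute Galois group of $F_v$. In this section $V=V_1\otimes V'$ is any tensor product of $E$-representations of $G$, equipped with stable lattices, and $V_1$ is de Rham. The algebra $W=\mathrm{End}(V_1)$ acts on $V$.

A *lift* of a cocycle $a\in Z^1(V)$ is a pair $(\xi,a')\in C^1(W)\times C^1(V)$ with
$$\partial\xi=0,\qquad \partial a'=-\xi\cup a .$$
Equivalently, $a+\epsilon a'$ is a cocycle for the deformation $V_\xi=V[\epsilon]$, where $\epsilon^2=0$ and $g$ acts by $(1+\epsilon\xi(g))g$. The lifts of $a$ form a vector space. If $\xi=\partial u$ with $u\in W$, then $1+\epsilon u$ identifies $V_\xi$ with the trivial deformation, and $a'+ua$ is a cocycle. The same definitions apply locally and modulo $p^n$.

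Fix a generator of $\mathbb Z_p(1)$. For a prime $q\nmid p$, let $\sigma_q$ be an element of inertia which the tame character sends to this generator. We also write $q$ for the norm of $q$.

**Definition 2.1.** Let $\gamma\in G$ fix $\mu_{p^\infty}$, and let $0\neq\eta\in W$. A cocycle $a\in Z^1(G,V)$ *deforms at $(\gamma,\eta)$* if there are constants $c,C$ and, for infinitely many $n$, primes $q_n\notin S$ with $q_n\equiv1 \pmod{p^n}$ and lifts $(\xi_n,a_n')$ of $Ca$ modulo $p^n$, unramified outside $S\cup\{q_n\}$, such that:

- $\mathrm{Frob}_{q_n}\to\gamma$ in $G$, and $\xi_n(\sigma_{q_n})\to c\eta$;
- for each finite $v\in S$, the restrictions of $(\xi_n,a'_n)$ to $G_v$ converge to a pair $(\xi_v,a_v')$.

The pairs $(c^{-1}\xi_v,(cC)^{-1}a'_v)$ are lifts of $a|_{G_v}$. We call them the *limit lifts*.

Let $b\in H^1(G,V^D)$ and $v\mid p$. A subspace $\mathcal D_v$ of the lifts of $a|_{G_v}$ is *adapted to $b$* if every $(\xi,a')\in\mathcal D_v$ has two properties:

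- $\xi$ is de Rham;
- whenever $\xi=\partial u$, the class of $a'+ua$ is orthogonal to $b$ under the local Tate pairing.

**Theorem 2.2.** *Assume the following.*

1. *$V$ is absolutely irreducible, no open subgroup of $G$ fixes a non-zero vector of $V$ or $V^D$, and $H^1(F_v,V)=0$ for $v\in S$ prime to $p$.*
2. *No non-zero class in $H^1(G,W)$ is de Rham at all $v\mid p$.*

*Let $G_0$ be the kernel of a semisimple representation of $G$, and suppose it acts trivially on $V_1$, $V'$ and $E(1)$. Let $\gamma_0\in G$ fix $\mu_{p^\infty}$ and have no eigenvalue $1$ on $V$. Let $0\ne\eta\in W$.*

*Let $a$ represent a non-zero class in $H^1(G,V)$, let $b\in H^1(G,V^D)$, and let $\mathcal D_v$ be adapted to $b$ for each $v\mid p$. Suppose that for all $g_1,g_2\in G_0$, the cocycle $a$ deforms at $([g_1,g_2]\gamma_0,\eta)$, with limit lifts in $\mathcal D_v$ for $v\mid p$. Then $b=\phi(a)$ for some $\phi\in\mathrm{Hom}_G(V,V^D)$.*

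*Proof.* Since $\gamma_0-1$ is invertible on $V^D$, we may represent $b$ by a cocycle with $b(\gamma_0)=0$. For $x\in V$ and $y\in V^D$, define $\{x,y\}\in W^D$ by $\{x,y\}(u)=\langle ux,y\rangle$.

*Step 1: the class of $\{a\cup b\}$ in $H^2(G,W^D)$ is zero.* It is locally trivial at $v\nmid p$, because $a$ is. At $v\mid p$, its pairing with $u\in H^0(F_v,W)$ is $\langle ua,b\rangle_v$. This is zero by adaptedness, applied to the zero lift. So by local duality the class is locally trivial at every place of $S$.

By Poitou–Tate duality, the locally trivial classes in $H^2(G,W^D)$ are dual to those in $H^1(G,W)$. The latter vanish by assumption 2. We may therefore choose $z\in C^1(G,W^D)$ with $\partial z=\{a\cup b\}$.

*Step 2: reciprocity.* For any lift $(\xi,a')$ of $a$, the cochain
$$\omega=\langle a'\cup b\rangle-\xi\cup z$$
is a 2-cocycle with values in $E(1)$. For a local lift at $v$, put $J_v(\xi,a')=\mathrm{inv}_v(\omega)$. This is linear in the lift. The identity $\partial(u\cup z)=\partial u\cup z+\langle ua\cup b\rangle$ gives
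$$J_v(\partial u,a')=\langle a'+ua,b\rangle_v.\tag{1}$$

Let $\gamma=[g_1,g_2]\gamma_0$, with limit lifts $(\xi_v^\gamma,a_v^\gamma)$. Cocycles with values in $V$, $V^D$ or $W^D$ are homomorphisms on $G_0$, so they kill $[g_1,g_2]$. In particular $b(\gamma)=0$. We claim that, with a universal sign,
$$\sum_{v\in S,\ v\nmid\infty}J_v(\xi^\gamma_v,a_v^\gamma)=\pm z(\gamma)(\eta).\tag{2}$$

After scaling, we may assume that $C=1$ and that $b$ and $z$ are integral. Fix $m$, and form $\omega_n$ modulo $p^m$ from the global lift $(\xi_n,a'_n)$. For large $n$, the cocycle $b$ vanishes modulo $p^m$ on $G_{q_n}$. On that group $z$ is then an unramified cocycle, and $\omega_n=-\xi_n\cup z$. The usual formula for the tame local pairing gives
$$\mathrm{inv}_{q_n}(\omega_n)=\pm z(\mathrm{Frob}_{q_n})\big(\xi_n(\sigma_{q_n})\big).$$
The invariants of $\omega_n$ sum to zero. They vanish outside $S\cup\{q_n\}$, and those at real places are killed by $2$. Letting $n$ and then $m$ tend to infinity proves (2).

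Formula (2) also holds with $z$ replaced by $z+z'$, for any $z'\in Z^1(G,W^D)$. Subtracting gives
$$\sum_v\mathrm{inv}_v(\xi_v^\gamma\cup z')=\mp z'(\gamma)(\eta).\tag{3}$$

*Step 3: comparison of $\gamma$ with $\gamma_0$.* We have $z'(\gamma)=z'(\gamma_0)$ for every cocycle $z'$. By (3), the family $(\xi_v^\gamma-\xi_v^{\gamma_0})_v$ is orthogonal to $H^1(G,W^D)$. By Poitou–Tate duality it comes from a class in $H^1(G,W)$. That class is de Rham, hence zero.

So each $\xi_v^\gamma-\xi_v^{\gamma_0}$ is a coboundary. By (1), $J_v$ vanishes on the difference of the two limit lifts. Here we use adaptedness if $v\mid p$, and $H^1(F_v,V)=0$ otherwise. Now (2) gives $z(\gamma)(\eta)=z(\gamma_0)(\eta)$.

On the other hand, $\partial z=\{a\cup b\}$ gives
$$z(\gamma)-z(\gamma_0)=z([g_1,g_2])=\{a(g_2),b(g_1)\}-\{a(g_1),b(g_2)\}.$$
Therefore
$$\langle\eta\, a(g_2),b(g_1)\rangle=\langle\eta\, a(g_1),b(g_2)\rangle\qquad(g_1,g_2\in G_0).\tag{4}$$

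*Step 4: conclusion.* The Lie algebra of $G/G_0$ is reductive, and it acts semisimply and without invariants on $V$ and $V^D$. Hence $H^1(G/G_0,V)=H^1(G/G_0,V^D)=0$, and restriction to $G_0$ is injective on both cohomology groups.

Let $P\subset V\oplus V^D$ be the span of $(a,b)(G_0)$. It is $G$-stable. It maps onto $V$, because $a|_{G_0}\neq0$. Identity (4) extends bilinearly to $P$, and shows that $P\cap V^D$ is orthogonal to $\eta V\ne0$. Since $V^D$ is irreducible, $P\cap V^D=0$. So $P$ is the graph of a $G$-map $\phi$. The class $b-\phi(a)$ vanishes on $G_0$, hence is zero. ∎

## 3. Diagonal classes deform

### 3.1 The classes

Choose stable lattices $T_i\subset V_i$ containing the images of the $\lambda_i$, and put $T=T_1\otimes T_2\otimes T_3(2)$. We take $S$ to contain the bad primes of $B$ and $K$, and the primes involved in the fixed Hecke operators $e$ and $\theta$ defined below.

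Let $q\notin S$ with $q\equiv1\pmod{p^n}$. Let $\Lambda\subset F_q^2$ be the standard lattice, and let $\Lambda_1,\Lambda_2,\Lambda_3$ be distinct sublattices of index $q$. We define three covers of $X$ by their level groups at $q$.

- $X_0$ has the Iwahori level stabilising $(\Lambda,\Lambda_1)$. The maps $d,d':X_0\to X$ remember $\Lambda$ and $\Lambda_1$ respectively.
- $X_1$ has as level the kernel of the character of the Iwahori subgroup given by the ratio of the diagonal entries, taken in the quotient $\Delta\cong\mathbb Z/p^n$ of $\mathbb F_q^\times$. The map $\mathrm{pr}:X_1\to X_0$ is an étale $\Delta$-torsor. We write $\langle x\rangle$ for the action of $x\in\Delta$.
- $Z$ has as level the stabiliser of $(\Lambda_1,\Lambda_2,\Lambda_3)$.

An element fixing three lines in $\mathbb F_q^2$ is scalar, so $Z$ maps to $X_1$. Together with the maps remembering $\Lambda_2$ and $\Lambda_3$, this gives a finite map $Z\to X_1\times X\times X$.

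For $Y\in\{X,X_0,X_1\}$, put $H(Y)=H^1(\bar Y,L_1)/\text{torsion}$. By strong approximation, the torsion in $H^*(\bar Y,L_1)$ is killed by a constant.

There is an operator $e$, independent of $q$, which kills the geometric $H^4$ of $Y\times X\times X$ and is non-zero on $\pi_1\otimes\pi_2\otimes\pi_3$. If $X$ is affine, take $e=1$. If $X$ is proper, fix a good prime $r$. The Hecke operator $\mathsf T_r^2-(r+1)^2\mathsf S_r$ kills $H^2\otimes E$ of each curve and is non-zero on each $\pi_i$. Apply it in all three factors and multiply by a fixed power of $p$.

Composing $e$, the Hochschild–Serre map, the Künneth projection and $1\otimes\lambda_2\otimes\lambda_3$ gives a map
$$H^4(Y\times X\times X,L_1\boxtimes L_2\boxtimes L_3(2))\longrightarrow H^1(F,H(Y)\otimes T_2\otimes T_3(2)).$$
It commutes with push-forward in $Y$ and with Hecke operators at $q$.

Let $D$ be the push-forward of $\delta$ along the diagonal. Applying the map above and then $\lambda_1$ to $D$ gives $\kappa\in H^1(F,T)$. The choice of $e$ changes its image in $H^1(F,V)$ only by a constant. The push-forward of $\delta$ from $Z$ likewise gives
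$$\kappa_q\in H^1(F,H(X_1)\otimes T_2\otimes T_3(2)).$$

**Lemma 3.1.** *The classes $\kappa$ and $\kappa_q$ are de Rham at all $v\mid p$. They are unramified outside $S$ and $S\cup\{q\}$ respectively.*

*Proof.* The classes in $H^4$ are supported on curves. The corresponding extensions are therefore subquotients of the geometric $H^3$ of the complements of these curves [J, §9]. Rationally, that cohomology is a summand of a Tate twist of the cohomology of a smooth variety. For non-trivial $L_i$ one uses a power of the universal abelian scheme. So it is de Rham [Ki].

At a good prime, the coefficient module is an unramified lattice with weights $\ge-1$. The restriction of the class to inertia lies in the Frobenius invariants of its twist by $-1$, and these vanish. ∎

For Theorem B we need a slightly more general notion. Fix $X,L_1,\lambda_1$, and let $T_2,T_3$ be lattices in arbitrary two-dimensional representations $V_2,V_3$ of $G$. We call $a\in H^1(G,T)$ a *limit of diagonal classes* in either of two cases:

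- $a$ is itself a diagonal class;
- $X$ is affine, and for each $n$ there are data $L_i^{(n)},\lambda_i^{(n)},T_i^{(n)}$ (for $i=2,3$) and $\delta^{(n)}$ as above, with isomorphisms $T_i^{(n)}/p^n\cong T_i/p^n$, whose diagonal class is congruent to $a$ modulo $p^n$.

**Theorem 3.2.** *Let $a$ be a non-torsion limit of diagonal classes. Let $\gamma\in[G,G]$ have distinct eigenvalues $\alpha$ and $\beta=\alpha^{-1}$ on $V_1$, and no eigenvalue $1$ on $V$. Put*
$$\eta=\frac{\gamma-\gamma^{-1}}{\alpha-\beta}\in\mathrm{End}(V_1).$$
*Then any cocycle representing $a$ deforms at $(\gamma,\eta)$, and the limits $\xi_v$ are de Rham for $v\mid p$. If $a$ is itself a diagonal class, the extensions of $E$ by $V_{\xi}$ defined by the limit lifts at $v\mid p$ are de Rham as well.*

The proof occupies the rest of this section. By Chebotarev's theorem, choose primes $q=q_n$ with $\mathrm{Frob}_q\to\gamma$. We require $\mathrm{Frob}_q$ to agree with $\gamma$ on each $T_i/p^n$, on $\mu_{p^n}$, and on the narrow ray class field whose modulus is the level of $K$.

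Then $q\equiv1\pmod{p^n}$. The central operator $\mathsf S_q$ acts by powers of $q$, hence trivially modulo $p^n$. By the Eichler–Shimura relation, $\mathsf T_q$ and its transpose act through $\lambda_i$ as $t_i:=\mathrm{tr}(\gamma|V_i)$ modulo $p^n$. At stage $n$ we use the data with superscript $(n)$, and omit the superscript.

### 3.2 The norm relation

Let $\kappa_0=\mathrm{pr}_*\kappa_q$, and put
$$\mathcal C=t_1t_2t_3-t_1^2-t_2^2-t_3^2+4 .$$
Expanding in eigenvalues gives $\mathcal C^2=\det(1-\gamma\,|\,V)$, so $\mathcal C\neq0$.

**Lemma 3.3.** *In $H^1(F,T/p^n)$ we have $\lambda_1d_*\kappa_0=0$ and $\lambda_1d'_*\kappa_0=\mathcal C\,a$.*

*Proof.* To a $\mathrm{GL}_2(F_q)$-orbit of triples of lattices, attach the push-forward of $\delta$ to $X^3$ from the curve whose level is the stabiliser of such a triple. Extended linearly to functions on triples, this rule commutes with the Hecke operators in the three factors. The diagonal orbit gives $D$.

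The stabiliser of $(\Lambda,\Lambda_2,\Lambda_3)$ contains the level of $Z$ with index $q-1$. So the first class is divisible by $q-1$.

The second class is attached to the orbit of $(\Lambda_1,\Lambda_2,\Lambda_3)$. Let $\mathsf T$ be the operator passing to sublattices of index $q$. Applying $\mathsf T\otimes\mathsf T\otimes\mathsf T$ to the diagonal gives the function which counts the lattices containing all three members of a triple with index $q$. On its support, this function is $q+1$ if the three members coincide, and $1$ otherwise.

Applying $\mathsf T\mathsf T^t$ in the $i$-th factor gives $q+1$ on the diagonal. It gives $1$ on those triples of the above support in which only the $i$-th member differs from the other two. Hence the orbit of $(\Lambda_1,\Lambda_2,\Lambda_3)$ gives
$$\Big(\mathsf T\otimes\mathsf T\otimes\mathsf T-\sum_i(\mathsf T\mathsf T^t)_i+2(q+1)\Big)D .$$
Modulo $p^n$, this operator acts through the $\lambda_i$ as $\mathcal C$. ∎

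### 3.3 The deformation

Let $\mathsf s$ and $\mathsf w$ be the Iwahori–Hecke operators at $q$ attached to the simple reflection and the Atkin–Lehner element. Then $\mathsf U=\mathsf s\mathsf w$ is the double coset of a diagonal matrix. The same matrix defines a correspondence $\mathsf U$ on $X_1$, which commutes with $\Delta$ and with $\mathrm{pr}_*$. Fix a generator $x_1$ of $\Delta$.

**Proposition 3.4.** *There are constants $c,c'$, a deformation $\tilde T$ of $T_1/p^n$ to $O_n[\epsilon]$ unramified outside $S\cup\{q\}$, and a Galois-equivariant map $\Phi:H(X_1)\to\tilde T$, such that:*

1. *$\Phi\equiv c'\lambda_1(d'_*-\beta d_*)\mathrm{pr}_*\pmod\epsilon$;*
2. *$\Phi\langle x_1\rangle=(1+c\epsilon)\Phi$ and $\Phi\mathsf U=\tilde{\mathsf U}\Phi$, where $\tilde{\mathsf U}$ is an $O_n[\epsilon]$-linear endomorphism congruent to $\alpha$ modulo $\epsilon$.*

*Proof.* *Step 1: a fixed projector.* The Hecke module $\pi_1^K$ is absolutely irreducible. It occurs in $H^*(\bar X,L_1)\otimes E$ only in the direct summand $\pi_1^K\otimes V_1$. On that summand $\lambda_1$ is given by a linear form on $\pi_1^K$. By the density theorem, some element of the full Hecke algebra acts as a rank one idempotent of $\pi_1^K$ with the same kernel as this form, and as zero on the complement of the summand.

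Multiplying by a power of $p$, we obtain an integral correspondence $\theta$ which kills $H^0(\bar X,L_1)$ and $H^2(\bar X,L_1)$, and satisfies
$$\theta=\iota\lambda_1\ \text{ on }H^1(\bar X,L_1),\qquad\lambda_1\iota=c_0 .$$
Here $c_0$ is a constant, and $\iota:T_1\to H^1(\bar X,L_1)$ commutes with Galois and with the Hecke operators outside $S$.

It follows that $\theta^2$ kills $H^0$ and $H^2$ with coefficients in $L_1/p^n$. By strong approximation, these groups are the same for $X_0$ as for $X$. Also, $\theta$ maps $H^1(\bar X,L_1/p^n)$ into $H^1(\bar X,L_1)/p^n$. So $\iota^\flat=\theta^2\iota$ and $\lambda^\flat=\lambda_1\theta^3$ are maps between $T_1/p^n$ and $H^1(\bar X,L_1/p^n)$, with
$$\iota^\flat\lambda^\flat=\theta^6,\qquad\lambda^\flat\iota^\flat=c_0^6 .$$

*Step 2: Iwahori level.* Put $M_0=H^1(\bar X_0,L_1/p^n)$. Since $q\equiv\mathsf S_q\equiv1$, the standard Hecke relations become
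$$\mathsf s^2=\mathsf w^2=1,\qquad d^*d_*=1+\mathsf s,\qquad d_*\mathsf s=d_*,\qquad \mathsf sd^*=d^*,$$
$$d_*d^*=2,\qquad d_*\mathsf w=d'_*,\qquad d_*\mathsf wd^*=\mathsf T_q .$$
Hence $\mathsf s\mathsf U\mathsf s=\mathsf U^{-1}$. The operator $\mathsf A=\mathsf U+\mathsf U^{-1}$ commutes with $\mathsf s$ and $\mathsf w$, and satisfies $\mathsf Ad^*=d^*\mathsf T_q$ and $d_*\mathsf A=\mathsf T_qd_*$. Define
$$\iota'=(\alpha^2-1)(\mathsf U-\beta)d^*\iota^\flat,\qquad\lambda'=\lambda^\flat d_*(\mathsf U-\beta),\qquad \mathsf t=\theta^6(\mathsf U^2-1)(\mathsf U-\beta)^2 .$$
Since $(\mathsf U-\alpha)(\mathsf U-\beta)=\mathsf U(\mathsf A-t_1)$, we get
$$\mathsf U\iota'=\alpha\iota',\qquad\lambda'\mathsf U=\alpha\lambda',\qquad\lambda'\iota'=c:=(\alpha^2-1)(\alpha-\beta)^2c_0^6 .$$

We claim that $\mathsf t=\iota'\lambda'$ on $M_0$. We have $\theta^6(1+\mathsf s)(t_1-\mathsf A)=0$, and
$$\mathsf U-\mathsf U^{-1}=(1+\mathsf s)\mathsf U-\mathsf U^{-1}(1+\mathsf s).$$
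So $\theta^6(\mathsf U^2-1)(t_1-\mathsf A)=0$. Therefore
$$\iota'\lambda'=\theta^6(\mathsf U^2-1)(\mathsf U-\beta)(1+\mathsf s)(\mathsf U-\beta)=\mathsf t+\beta\,\theta^6(\mathsf U^2-1)(t_1-\mathsf A)\mathsf s=\mathsf t .$$

*Step 3: the extension.* Map $O[\Delta]\to O_n[\epsilon]$ by $x_1\mapsto1+\epsilon$, and put
$$M=H^1\big(\bar X_0,\ \mathrm{pr}_*L_1\otimes_{O[\Delta]}O_n[\epsilon]\big).$$
There is an exact sequence $M_0\xrightarrow{j}M\xrightarrow{\varrho}M_0$ with $j\varrho=\epsilon$. It is equivariant for Galois, $\theta$ and $\mathsf U$. By Step 1, $\theta^2$ kills $\ker j$ and $\mathrm{coker}\,\varrho$. So $\lambda'$ kills $\ker j$, and $\iota'$ takes values in the image of $\varrho$.

We may therefore form the pull-back
$$M'=\{(y,x)\in M\times T_1/p^n:\ \varrho y=\iota'x\},$$
which is an extension of $T_1/p^n$ by $j(M_0)$, and push it out along $\lambda'$. The result is a self-extension $\tilde T$ of $T_1/p^n$ killed by $p^n$. This is the same as a deformation to $O_n[\epsilon]$. The operators $\mathsf U$ on $M$ and $\alpha$ on $T_1/p^n$ induce $\tilde{\mathsf U}$.

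Define $\Phi_0:M\to M'\to\tilde T$ by $y\mapsto(\mathsf ty,\lambda'\varrho y)$. It intertwines $\mathsf U$ with $\tilde{\mathsf U}$, and it reduces to $\lambda'\varrho$ modulo $\epsilon$. Since $\lambda'\mathsf t=c\lambda'$, we have $\Phi_0(\epsilon y)=c\epsilon\,\Phi_0(y)$.

Compose $\Phi_0$ with the natural map $H^1(\bar X_1,L_1)\to M$, and multiply by a constant killing the torsion. This is $\Phi$. Property 1 holds because $d_*\mathsf U=d'_*$. ∎

### 3.4 Proof of Theorem 3.2

We use only properties 1 and 2 of $\Phi$. By Lemma 3.3, the class $\Phi(\kappa_q)$ reduces modulo $\epsilon$ to $Ca$, with $C=c'\mathcal C$. After multiplying $\Phi$ by a constant, we may assume that $C$ times the given cocycle is integral and represents this class. Choosing a basis of $\tilde T$ and adjusting by a coboundary, we obtain a lift $(\xi_n,a_n')$ of $Ca$ modulo $p^n$. It is unramified outside $S\cup\{q\}$ by Lemma 3.1.

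Local Galois groups are topologically finitely generated. So the restrictions to the $G_v$, for $v\in S$, converge along a subsequence.

*The image of $\Phi$ is large.* Let $H_{\rm cusp}\subset H(X_1)$ be the saturated cuspidal sublattice. We claim that, for some fixed $\nu$ and all large $n$,
$$\Phi(H_{\rm cusp})\supset p^\nu\tilde T.\tag{5}$$
The class $Ca$ is non-torsion in the finitely generated module $H^1(G,T)$, so it is non-zero modulo some fixed $p^{\nu_0}$. Hence the image of $\Phi$ modulo $\epsilon$ contains a vector not divisible by $p^{\nu_0}$.

Let $\mathcal J\subset O[G_F]$ be the two-sided ideal generated by the elements $xy-yx$. It maps $H(X_1)$ into $H_{\rm cusp}$, since the Galois action on boundary cohomology is abelian. Its image in $\mathrm{End}(T_1)$ has finite index, since $V_1$ is absolutely irreducible. So $\Phi(H_{\rm cusp})$ modulo $\epsilon$ contains a constant multiple of $T_1/p^n$. As $\Phi(H_{\rm cusp})$ is stable under $c\epsilon$, (5) follows.

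*Ramification at $q$.* A cuspidal representation occurring in $H(X_1)$ is, at $q$, a subquotient of a tame principal series. Its two inducing characters give the eigenvalues of the operators $\mathsf U\langle x\rangle$. By local–global compatibility [Ca], they also give the semisimplified Galois representation at $q$.

Concretely, fix a Frobenius lift $\varphi$. There are an element $x_0\in\Delta$, a surjection $x:I_q\to\Delta$, and integers $i,i'$ depending on normalisations, such that for all $\sigma\in I_q$ we have on $H_{\rm cusp}$
$$(\sigma\varphi-q^iR)(\sigma\varphi-q^{i'}R^{-1})=0,\qquad R=\mathsf U\langle x_0+x(\sigma)\rangle .$$
Modulo $p^n$, this says $\sigma\varphi+(\sigma\varphi)^{-1}=R+R^{-1}$.

Choose the generator $x_1$ to be $x(\sigma_q)$, and put $r_n=\xi_n(\sigma_q)$. Transfer the identity to $\tilde T$ using (5), and subtract the case $\sigma=1$ from the case $\sigma=\sigma_q$. We get
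$$p^\nu\big(r_n\gamma-\gamma^{-1}r_n-c(\alpha-\beta)\big)=0\quad\text{in }\mathrm{End}(T_1)/p^n .$$
Since $q\equiv1\pmod{p^n}$, the relation in the tame Galois group shows that $r_n$ commutes with $\gamma$. Since $\eta^2=1$, it follows that $r_n\to c\eta$. Thus $a$ deforms at $(\gamma,\eta)$.

*Behaviour at $v\mid p$.* We use the following theorem of T. Liu [TL], valid for all $p$. Let $\mathcal T$ be a lattice with an action of the Galois group of a $p$-adic field. Suppose that each $\mathcal T/p^m$ is a quotient of a lattice in a semistable representation with Hodge–Tate weights in a fixed interval. Then $\mathcal T[1/p]$ is semistable.

The representations $H(X_1)\otimes E$ have Hodge–Tate weights in a fixed interval. The level at $v$ is fixed, so only finitely many inertial types occur [Sa]. Hence they all become semistable over one finite extension of $F_v$. By (5), $\tilde T/p^{n-\nu}\cong p^\nu\tilde T$ is a quotient of a sublattice of $H(X_1)$. Liu's theorem shows that $\xi_v$ is de Rham.

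If $a$ is itself a diagonal class, then $T_2$ and $T_3$ are fixed. The extension defined by $\kappa_q$ is de Rham by Lemma 3.1. A de Rham extension of semistable representations is semistable, so it too becomes semistable over a fixed field. It maps to the extension defined by $\Phi(\kappa_q)$, with cokernel killed by $p^\nu$. The same argument shows that the limit extension is de Rham. ∎

## 4. Proof of Theorem A

We first check hypotheses that are common to Theorems A and B.

By temperedness [Bl] and local–global compatibility [Ca, Sa], the Weil–Deligne representations of $V$ are pure of weight $-1$. Hence $H^1(F_v,V)=0$ for $v\nmid p$. For $v\mid p$, the space $H^1_f(F_v,V)=H^1_g(F_v,V)$ is its own annihilator [BK]. No open subgroup has invariants on $V\cong V^D$.

Newton and Thorne [NT] proved that $H^1_f(F,\mathrm{End}\,V_1)=0$ for every non-CM regular algebraic cuspidal representation of $\mathrm{GL}_2$ over a totally real field, and for every $p$. By purity, $H^1_f=H^1_g$ for $\mathrm{End}\,V_1$ at $v\mid p$, and $H^1_f=H^1$ at the other finite places. This gives assumption 2 of Theorem 2.2.

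**Lemma 4.1.** *Suppose that $V_1$ is not CM. Suppose also that either $V$ is absolutely irreducible, or $V_2$ and $V_3$ have finite projective image. Then some $\gamma_0\in[G,G]$ has distinct eigenvalues on $V_1$ and no eigenvalue $1$ on $V$.*

*Proof.* Let $\mathcal G$ be the Zariski closure of $G$ in $\prod\mathrm{GL}(V_i)$ over $\bar E$. It is reductive. Its first projection contains $\mathrm{SL}(V_1)$, because $V_1$ is irreducible, is not induced, and has distinct Hodge–Tate weights. So $\mathrm{Lie}\,\mathcal G$ has a unique simple ideal $\mathfrak s\cong\mathfrak{sl}_2$ acting non-trivially on $V_1$, and $G$ normalises it.

On each of $V_2$ and $V_3$, the action of $\mathfrak s$ is trivial or standard. If exactly one were standard, $V^{\mathfrak s}$ would be a proper non-zero subrepresentation. Both alternative hypotheses exclude this case. So $\mathfrak s$ has only odd weights on $V$.

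A general element of the corresponding subgroup therefore satisfies both conditions. They are Zariski open conditions, and $[G,G]$ is dense in $[\mathcal G,\mathcal G]$. ∎

Let $G_0$ be the kernel of $V_1\oplus V_2\oplus V_3\oplus E(1)$. Theorem 3.2 applies to every $[g_1,g_2]\gamma_0$ with $g_i\in G_0$, always with the same $\eta$.

Now let $a$ represent $\kappa\ne0$, and let $b\in H^1_f(F,V)\cong H^1_f(F,V^D)$. For $v\mid p$, let $\mathcal D_v$ consist of the lifts for which both $\xi$ and the extension defined by $a+\epsilon a'$ are de Rham. This is a subspace, because Baer sums are subquotients of direct sums.

If $(\partial u,a')\in\mathcal D_v$, then $a'+ua$ lies in $H^1_g=H^1_f$, so it is orthogonal to $b$. Thus $\mathcal D_v$ is adapted to $b$. It contains the limit lifts by Theorem 3.2.

Theorem 2.2 and Schur's lemma give $b\in E\kappa$. Finally, $\kappa\in H^1_f(F,V)$ by Lemma 3.1. ∎

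## 5. Proof of Theorem B

### 5.1 The class of Bertolini, Seveso and Venerucci

Write $V=V_1\otimes V_2\otimes V_3(2)$, where $V_1,V_2,V_3$ are Tate twists of the representations of $f,g,h$. Choose ordinary $p$-stabilisations and Hida families through them. These give $G_p$-stable lines $V_i^+\subset V_i$, with quotients $V_i^-$.

Let $\mathrm{Fil}^2V$ be the sum of the three subspaces in which two of the factors are $V_i^+$. Let $V^+=V_1^+\otimes V_2\otimes V_3(2)$. Both subspaces are Lagrangian.

The representation $V$ is crystalline and pure of weight $-1$. So every $G_p$-subquotient has $H^0=H^2=0$, and its $H^1$ has the same dimension as the subquotient itself. Since $k\ge l+m$, the Hodge–Tate weights of $V^+$ are $\geq1$ and those of $V/V^+$ are $\le0$. Hence
$$H^1_f(\mathbb Q_p,V)=H^1(\mathbb Q_p,V^+).$$

In [BSV, §8], a class is constructed over the product of the three Hida families. Let $a\in H^1(G,V)$ be its specialisation at $(k,l,m)$, projected from the common tame level to $V$. We use two results of [BSV].

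- The restriction $a|_{G_p}$ lies in $H^1(\mathbb Q_p,\mathrm{Fil}^2V)$.
- Under our hypotheses, if the central $L$-value is non-zero, then the projection can be chosen so that $a|_{G_p}\notin H^1_f(\mathbb Q_p,V)$. This is their Theorem B. There is no exceptional zero, because $p$ does not divide the levels.

Thus $a$ has non-zero image in the line $H^1(\mathbb Q_p,V_1^-\otimes V_2^+\otimes V_3^+(2))$.

**Lemma 5.1.** *A constant multiple of $a$ is a limit of diagonal classes, on a modular curve of level $\Gamma_0(p)$ at $p$. The map $\lambda_1$ factors through an ordinary projector, and the isomorphisms $T_i^{(n)}/p^n\cong T_i/p^n$ respect the ordinary filtrations.*

*Proof.* The class of [BSV, §8.1] is built from an invariant section $\mathrm{Det}$ of a tensor product of three sheaves of locally analytic functions. One applies the diagonal Gysin map, the Hochschild–Serre and Künneth maps, an Atkin–Lehner operator at $p$ in the first factor, and the projections to the three ordinary families.

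In weight $(k,l',m')$, the section $\mathrm{Det}$ is the function
$$\det(x,y)^{(k+l'-m'-2)/2}\,\det(x,z)^{(k+m'-l'-2)/2}\,\det(y,z)^{(l'+m'-k-2)/2}$$
where $\det(y,z)$ is a unit, and it is zero elsewhere.

Take $l'-l=m'-m=2(p-1)p^{n+n_0}$, with $n_0$ large and fixed. This weight is balanced, and the last exponent exceeds $n$. So $\mathrm{Det}$ is congruent modulo $p^n$ to the polynomial $\delta^{(n)}$ given by the same formula. That polynomial is an invariant in the tensor product of the lattices of homogeneous polynomials of degrees $k-2$, $l'-2$ and $m'-2$. We place the determinant twist on the second factor.

Define $\lambda_i^{(n)}$ by including polynomials in locally analytic functions and applying the specialisations of the maps above. This makes sense because $H^1$ of an affine curve commutes with specialisation. Being specialisations of fixed maps, the $\lambda_i^{(n)}$ have bounded denominators, and the first is independent of $n$.

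On small weight discs the family representations have filtered lattices, and a constant multiple of the family class is integral. For $n_0$ large, continuity in the weight gives the required congruences. Shrinking the tame level to make it neat multiplies the classes by a constant. ∎

So Theorem 3.2 applies to $a$. Let $b\in H^1_f(\mathbb Q,V)$. The local cohomology of $V$ vanishes away from $p$, so global reciprocity gives
$$\langle a,b\rangle_p=0.\tag{6}$$

### 5.2 The case $l=m=1$

We begin as in [DR2]. Each of $g$ and $h$ has two ordinary stabilisations, so there are four classes $a$. Their images lie in four independent lines of the four-dimensional space $H^1(\mathbb Q_p,V/V^+)$, and hence span it. By (6), every element of $H^1_f(\mathbb Q,V)$ is trivial at $p$.

Let $V'$ be an irreducible summand of $V_2\otimes V_3(2)$. Then $V_1\otimes V'$ is absolutely irreducible, because $V_1$ remains absolutely irreducible on open subgroups. One of the four classes has a projection $a_0\in H^1(G,V_1\otimes V')$ which is non-zero at $p$. Projecting the lifts given by Theorem 3.2 shows that $a_0$ deforms.

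Let $b\in H^1_f(\mathbb Q,(V_1\otimes V')^D)$. Since $b$ is trivial at $p$, the space of all lifts with $\xi$ de Rham is adapted to $b$. Theorem 2.2 gives $b=\phi(a_0)$, where $\phi$ is zero or an isomorphism. Localising at $p$ shows that $\phi=0$. As $V\cong V^D$ is a direct sum of such representations $(V_1\otimes V')^D$, we conclude that $H^1_f(\mathbb Q,V)=0$.

### 5.3 The case $(l,m)\neq(1,1)$

The pairing between $H^1(\mathbb Q_p,\mathrm{Fil}^2V)$ and $H^1(\mathbb Q_p,V^+)$ factors through the perfect pairing between the lines
$$H^1(\mathbb Q_p,V_1^-\otimes V_2^+\otimes V_3^+(2))\quad\text{and}\quad H^1(\mathbb Q_p,V_1^+\otimes V_2^-\otimes V_3^-(2)).$$
So (6) shows that $b|_{G_p}\in H^1(\mathbb Q_p,\mathrm{Fil}^2V)$.

Choose the cocycle $a$ to take values in $\mathrm{Fil}^2V$ on $G_p$. Let $W^+\subset W$ be the stabiliser of $V_1^+$. Let $\mathcal D_p$ be the space of lifts of the form
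$$(\xi^++\partial u,\ a^+-ua+\partial x),$$
where $\xi^+$ is a de Rham cocycle with values in $W^+$, the cochain $a^+$ has values in $\mathrm{Fil}^2V$, $u\in W$ and $x\in V$.

This space is adapted to $b$. Indeed, if $\xi^++\partial u=\partial u'$, then $u'-u\in W^+$, because $H^0(\mathbb Q_p,W/W^+)=0$. The class of $a^++(u'-u)a+\partial x$ then lies in $H^1(\mathbb Q_p,\mathrm{Fil}^2V)$, which is isotropic.

**Lemma 5.2.** *The limit lifts at $p$ can be taken in $\mathcal D_p$.*

*Proof.* Compose $\Phi$ with the ordinary projector through which $\lambda_1$ factors. This preserves both properties in Proposition 3.4, so §3.4 applies unchanged. Let $H$ be the ordinary part of $H(X_1)$. It has a saturated $G_p$-stable submodule $H^+$ such that inertia acts on $H^+$ and $H/H^+$ by the same characters as on $V_1^+$ and $V_1^-$.

Take $\sigma\in I_p$ with $\chi(\sigma)=1+p$, and let $\mu^+\neq\mu^-$ be its eigenvalues on $V_1^+$ and $V_1^-$. For $y\in G_p$, the relation $(\sigma-\mu^+)y(\sigma-\mu^-)=0$ holds on $H$. By (5) it holds on the limit deformation of $V_1$. So $\ker(\sigma-\mu^+)$ is a $G_p$-stable lift of $V_1^+$, and it contains all limits of elements of $\Phi(H^+)$. This lift defines $\mathrm{Fil}^2V_\xi$.

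Let $Q$ be the quotient of $H\otimes T_2^{(n)}\otimes T_3^{(n)}(2)$ by its $\mathrm{Fil}^2$. There is an exact sequence
$$0\to Q_1\oplus Q_2\oplus Q_3\to Q\to Q_0\to0,$$
where inertia acts on $Q_i$ by $\chi^{e_i}$, with
$$e_0=\tfrac{4-k-l'-m'}2,\qquad e_1=\tfrac{2+k-l'-m'}2,\qquad e_2=\tfrac{2+l-k-m}2,\qquad e_3=\tfrac{2+m-k-l}2 .$$
The integers $e_2,e_3\le0$ are independent of $n$. The integers $e_0,e_1$ are negative, and converge $p$-adically to non-zero limits, since $k\ge l+m\geq 3$.

For the twist of an unramified representation by $\chi^j$, the group $H^1_g$ is zero if $j<0$, and consists of the unramified classes if $j=0$ [BK]. The class $\kappa_q$ is de Rham. Its image in $H^1(\mathbb Q_p,Q\otimes E)$ therefore comes from a de Rham class for $Q_1\oplus Q_2\oplus Q_3$, which is unramified. So the image of $\kappa_q$ in $H^1(I_p,Q)$ is torsion.

The torsion of $H^1(I_p,Q_i)$ is zero if $e_i=0$, and is killed by $(1+p)^{e_i}-1$ otherwise. Since $H^0(I_p,Q_0)=0$, it follows that the torsion of $H^1(I_p,Q)$ is killed by a constant. So a constant multiple of $\kappa_q|_{I_p}$ is a coboundary plus a cocycle with values in $\mathrm{Fil}^2$.

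Apply $\Phi$ and pass to the limit, using compactness. The image of $a+\epsilon a'$ in $H^1(\mathbb Q_p,V_\xi/\mathrm{Fil}^2V_\xi)$ is then unramified. It is zero, because this module has no $G_p$-invariants.

Finally, choose $u$ so that $1+\epsilon u$ carries the lift of $V_1^+$ to $V_1^+[\epsilon]$. Then $\xi-\partial u$ has values in $W^+$. Since $H^0(\mathbb Q_p,V/\mathrm{Fil}^2V)=0$, the cochain $a'+ua$ is a coboundary modulo $\mathrm{Fil}^2V$. So $(\xi,a')\in\mathcal D_p$. ∎

Theorem 2.2 now gives $b\in Ea$. But $b$ is crystalline at $p$ and $a$ is not. Hence $b=0$, and Theorem B is proved. ∎
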